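\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.3in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\pl}{\partial}
\newcommand{\gm}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\renewcommand{\rho}{\varrho}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\ds}{\,\mathrm ds}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator*{\essup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\essosc}{ess\,osc}

\begin{document}

\title[A doubly nonlinear equation of the second kind]{On the H\"older regularity of solutions to a doubly nonlinear equation of the second kind}
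\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded weak solutions are locally H\"older continuous for a class of parabolic equations with measurable coefficients modeled on
\[
|\pl_tu|^{q-1}\pl_tu-\Delta_pu=0,\qquad p>1,\quad q>0.
\]
We also prove an intrinsic Harnack inequality for $q\le p-1$, and the uniqueness of weak solutions with continuous data. The proofs rest on the fact that envelopes of solutions with respect to time satisfy elliptic inequalities. This gives an expansion of positivity in space, which is combined with intrinsic scaling.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

Doubly nonlinear parabolic equations come in two kinds, with prototypes
\[
\pl_t\big(|u|^{q-1}u\big)=\Delta_pu\qquad\text{and}\qquad |\pl_tu|^{q-1}\pl_tu=\Delta_pu .
\]
H\"older regularity for the first kind is the subject of \cite{BDL,BDLS,LS}. This note concerns the second kind, which is the gradient flow of the $p$-Dirichlet integral in the Banach space $L^{q+1}$. It has a classical existence theory \cite{Colli,CV}, but a De Giorgi--Nash--Moser theory has been missing.

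Let $E\subset\rr^N$ be open, $E_T=E\times(0,T]$, $p>1$ and $q>0$. Writing $[s]^q=|s|^{q-1}s$, we consider
\begin{equation}\label{eq}
a(x,t)[\pl_tu]^q-\dvg\A(x,Du)=0\quad\text{weakly in }E_T .
\end{equation}
Here $a$ is measurable and $\A=D_\xi F$, where $F(x,\xi)$ is measurable in $x$, convex and $C^1$ in $\xi$, and $F(x,0)=0$. For positive constants $C_o$ and $C_1$ we assume
\begin{equation}\label{str}
C_o\le a\le C_1,\qquad \A(x,\xi)\cdot\xi\ge C_o|\xi|^p,\qquad|\A(x,\xi)|\le C_1|\xi|^{p-1}.
\end{equation}
In the first two theorems we also assume that
\begin{equation}\label{hom}
\text{if }q<p-1,\text{ then }F(x,\lambda\xi)=\lambda^pF(x,\xi)\text{ for all }\lambda>0 .
\end{equation}
An example is $F=\frac1p(G(x)\xi\cdot\xi)^{p/2}$ with a measurable, bounded, symmetric, uniformly elliptic matrix $G$. The \emph{data} are $p,q,N,C_o,C_1$, and $\gm$ denotes positive constants that depend only on them.

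Let $K_\rho(y)=y+(-\rho,\rho)^N$ and $K_\rho=K_\rho(0)$. The time scale that \eqref{eq} attaches to an amplitude $k$ and a length $\rho$ is
\[
\theta(k,\rho)=k^{\frac{q+1-p}q}\rho^{\frac pq}.
\]
Weak solutions are defined in Section~\ref{S:notion}. They may change sign.

\begin{theorem}\label{T1}
Let $p>1$ and $q>0$. Every locally bounded weak solution $u$ to \eqref{eq} -- \eqref{hom} is locally H\"older continuous in $E_T$. In quantitative form, there are $\gm>1$ and $\beta\in(0,1)$, depending only on the data, with the following property. For $\omega>0$ put $Q_r=K_r(x_o)\times(t_o-\theta(\omega,r),t_o]$. If $\overline{Q_\rho}\subset E_T$ and $\essosc_{Q_\rho}u\le\omega$, then
\[
\essosc_{Q_r}u\le\gm\,\omega\Big(\frac r\rho\Big)^\beta\qquad\text{for all }0<r\le\rho .
\]
\end{theorem}

\begin{theorem}\label{T2}
Let $0<q\le p-1$. There are $c,\gm>0$, depending only on the data, with the following property. Let $u\ge0$ be a continuous weak solution to \eqref{eq} -- \eqref{hom}, let $u(x_o,t_o)>0$, and put $\theta_o=\theta(u(x_o,t_o),\rho)$. If $\overline{K_{5\rho}(x_o)}\times[t_o-\theta_o,t_o+c\theta_o]\subset E_T$, then
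\[
u(x_o,t_o)\le\gm\inf_{K_\rho(x_o)}u(\cdot,t_o+c\theta_o).
\]
\end{theorem}

For $q=p-1$ we have $\theta_o=\rho^{p/(p-1)}$, so the waiting time does not depend on $u$.

\begin{theorem}\label{T3}
Let $p>1$ and $q>0$, let $E$ be bounded, and let $a=a(x)$. Let $u$ and $v$ be weak solutions to the Cauchy--Dirichlet problem for \eqref{eq} -- \eqref{str} with data $u_o,v_o\in C(\overline E)\cap W^{1,p}(E)$. Then $u$ and $v$ are bounded, and $u_o\le v_o$ implies $u\le v$. In particular, there is at most one weak solution for each such datum.
\end{theorem}

\begin{remark}
Since $a$ is only measurable, Theorems~\ref{T1} and \ref{T2} cover any term $b(x,t,u,\pl_tu,Du)$ that is comparable to $[\pl_tu]^q$. An instance is Barenblatt's equation of elasto-plastic filtration in a heterogeneous medium, $\pl_tu+\mu|\pl_tu|=\dvg(G(x)Du)$ with $|\mu|<1$.
\end{remark}

\begin{remark}
The field $\A$ cannot be allowed to depend measurably on $t$. Chen and Safonov \cite{CS} showed that both the H\"older estimate and the Harnack inequality fail for $a(x,t)\pl_tu=\pl_x(b(x,t)\pl_xu)$ if $a$ and $b$ are only assumed to lie between two positive constants. Some restriction on $q$ is needed in Theorem~\ref{T2}, because the inequality fails for $q=1$ and $p<\frac{2N}{N+1}$; see \cite{DGV}. We do not know whether \eqref{hom} can be dropped, or whether Theorem~\ref{T3} holds for discontinuous data.
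\end{remark}

\subsection{Novelty and Significance}

When $q=1$ and $a\equiv1$, Theorems~\ref{T1} and \ref{T2} are classical results on the parabolic $p$-Laplacian \cite{CD,DB,DGV08}. When $q\neq1$, the closest results are due to Hynd and Lindgren, who studied the prototype with $q=p-1$ in connection with the optimal Poincar\'e inequality \cite{HL1}. For $p\ge2$ they proved that its \emph{viscosity} solutions are Lipschitz in space and H\"older in time \cite{HL3}; see \cite{HL2} for a nonlocal version. Partial regularity for systems with quadratic growth is proved in \cite{Hynd}.

To our knowledge, the continuity of weak solutions and the Harnack inequality were open even for the prototype with $q=p-1\ne1$. Theorem~\ref{T1} treats weak solutions, measurable coefficients and all exponents. As for uniqueness, the abstract theory gives it when one of the two operators is linear and self-adjoint \cite{Colli,CV}. We know of no earlier result like Theorem~\ref{T3} for weak solutions with $p\ne2$ and $q\neq1$.

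The absence of a restriction on $p$ and $q$ sets \eqref{eq} apart from equations of the first kind. For those, H\"older continuity extends to parts of the ranges left out by \cite{BDL,BDLS,LS}, see \cite{CHSSY,Sk}, but bounded discontinuous solutions exist beyond critical thresholds \cite{Crit}.

Our plan is that of Liao and Sch\"atzler \cite{LS}. They replace the solution by an auxiliary function that is a super-solution of a simpler equation, import the space expansion of positivity from that equation, and obtain everything else from energy estimates. Following \cite{CD}, they cut a wide cylinder into intrinsic ones with a common top, and spread the information found in one of them. Section~\ref{S:fast} proceeds in the same way.

The auxiliary function in \cite{LS} is built from a truncation. Truncations do not suffice here, because $a[\pl_tu]^q(u-k)_+$ is not a time derivative. The new ingredient is an energy inequality for the \emph{running maximum in time} of a sub-solution (Proposition~\ref{P:run}). It shows that envelopes in time are sub-solutions of an \emph{elliptic} equation, which serves as our simpler equation.

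Several other devices are borrowed. Monotone envelopes appear in the parabolic Aleksandrov estimate for non-divergence equations \cite{Tso}. The time weight in Lemma~\ref{L:slow} is modeled on the change of variables in \cite{DGV08}. The covering argument in Lemma~\ref{L:ink} is that of Krylov and Safonov \cite{KS}. The choice of a good cube in Section~\ref{S:fast} is a simple form of the clustering argument of \cite{DGV06}. Theorem~\ref{T2} is deduced from Theorem~\ref{T1} by the point selection used in \cite{DB,KS}. The doubling of the time variable in Section~\ref{S:uniq} comes from the theory of viscosity solutions \cite{CIL}.

\subsection{Notion of Solution}\label{S:notion}

For a bounded open set $D\subset\rr^N$ and a bounded interval $I$, let
\[
\mathcal V(D\times I)=L^p\big(I;W^{1,p}(D)\big)\cap W^{1,q+1}\big(I;L^{q+1}(D)\big).
\]
A function $u$ is a weak sub(super)-solution to \eqref{eq} if, whenever $\overline{D\times I}\subset E_T$, it belongs to $\mathcal V(D\times I)$ and
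\[
\iint_{D\times I}\big(a[\pl_tu]^q\vp+\A(x,Du)\cdot D\vp\big)\dx\dt\le(\ge)\,0
\]
for all non-negative $\vp\in C_o^\infty(D\times I)$. By density and separability, the corresponding inequality then holds on almost every time slice, for all non-negative $\vp\in W_o^{1,p}(D)\cap L^{q+1}(D)$. A weak solution satisfies both inequalities. It solves the Cauchy--Dirichlet problem with datum $u_o$ if moreover
\[
u\in\mathcal V(E_T),\qquad u(\cdot,0)=u_o,\qquad u(\cdot,t)-u_o\in W^{1,p}_o(E)\ \text{ for a.e. }t .
\]

Functions in $\mathcal V(D\times I)$ are always taken to be absolutely continuous on $\overline I$ for a.e.~$x$. Thus every time slice is defined. A pointwise bound on a set $K\times J$ is meant for a.e.~$x\in K$ and all $t\in J$.

\section{Energy Estimates}

We shall use two invariances. If $u$ is a sub(super)-solution, then
\[
k^{-1}\big(u(y+\rho x,\,s+\theta(k,\rho)t)-\mathrm{const}\big)
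\]
is a sub(super)-solution of an equation with potential $(\rho/k)^pF(y+\rho x,k\xi/\rho)$. Also, $-u$ is a super(sub)-solution for the potential $F(x,-\xi)$. Both operations preserve \eqref{str} and \eqref{hom}. Note that
\[
\tfrac{C_o}p|\xi|^p\le F(x,\xi)\le\tfrac{C_1}p|\xi|^p,\qquad\theta(kk',\rho\rho')=\theta(k,\rho)\,\theta(k',\rho').
\]

In the next two propositions, $I=(t_0,t_1)$, and $w\in\mathcal V(D\times I)$ and $g\in L^{\frac{q+1}q}(D\times I)$ satisfy
\begin{equation}\label{wg}
\dvg\A(x,Dw)\ge g\quad\text{weakly in }D\times I .
\end{equation}
For instance, $w$ may differ from a sub-solution $u$ by a smooth function of $t$, with $g=a[\pl_tu]^q$.

\begin{proposition}\label{P:run}
Let $\psi\in W^{1,p}(D)\cap L^{q+1}(D)$ satisfy $\psi\ge w(\cdot,t_0)$ and $(w(\cdot,t)-\psi)_+\in W^{1,p}_o(D)$ for a.e.~$t\in I$. Define
\[
M(x,t)=\max\Big\{\psi(x),\ \max_{t_0\le s\le t}w(x,s)\Big\}.
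\]
Then $M(\cdot,t_1)-\psi\in W^{1,p}_o(D)$, $\ \pl_tM=\chi_{\{M=w\}}\pl_tw\ge0$ a.e., and
\begin{equation}\label{run}
\int_DF\big(x,DM(\cdot,t_1)\big)\dx+\iint_{D\times I}g\,\pl_tM\dx\dt\le\int_DF(x,D\psi)\dx .
\end{equation}
\end{proposition}

\begin{proof}
For a.e.~$x$, the function $M(x,\cdot)$ is absolutely continuous and non-decreasing, and it is locally constant where $M>w$. This gives the formula for $\pl_tM$.

Extend $g$ by zero outside $I$. For $h>0$ and $\sigma\in(0,h)$, let $g^{h,\sigma}(\cdot,t)$ be the value of $g$ at the first point of $\sigma+h\mathbb Z$ that is not smaller than $t$. With $r=\frac{q+1}q$,
\[
\fint_0^h\|g^{h,\sigma}-g\|_{L^r}^r\,\mathrm d\sigma=\fint_0^h\|g(\cdot,\cdot+\tau)-g\|^r_{L^r}\,\mathrm d\tau\to0\quad\text{as }h\to0 .
\]
So we may choose $\sigma=\sigma(h)$ such that $g^h:=g^{h,\sigma}\to g$ in $L^r$. We may also arrange that at each grid point $s_1<\dots<s_n$ in $I$, the slice $w(\cdot,s_i)$ lies in $W^{1,p}(D)$, satisfies \eqref{wg}, and has $(w(\cdot,s_i)-\psi)_+\in W^{1,p}_o(D)$.

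Put $s_0=t_0$, $M_0=\psi$ and $M_i=\max\{M_{i-1},w(\cdot,s_i)\}$. The increment $\vp_i=M_i-M_{i-1}$ satisfies
\[
0\le\vp_i\le(w(\cdot,s_i)-\psi)_+,\qquad\vp_i\le|w(\cdot,s_i)-w(\cdot,s_{i-1})|.
\]
By the first bound, $\vp_i$ is an admissible test function at time $s_i$. We have $DM_i=Dw(\cdot,s_i)$ a.e.~in $\{\vp_i>0\}$, and $D\vp_i=0$ a.e.~elsewhere. Hence convexity gives
\[
\int_D\big(F(x,DM_i)-F(x,DM_{i-1})\big)\dx\le\int_D\A(x,Dw(\cdot,s_i))\cdot D\vp_i\dx\le-\int_Dg(\cdot,s_i)\vp_i\dx .
\]
Let $M^h$ interpolate the $M_i$ linearly in time, with $M^h=M_n$ on $[s_n,t_1]$. Summing over $i$,
\begin{equation}\label{disc}
\int_DF(x,DM_n)\dx+\iint_{D\times I}g^h\,\pl_tM^h\dx\dt\le\int_DF(x,D\psi)\dx .
\end{equation}

The second bound on $\vp_i$ gives $\|\pl_tM^h\|_{L^{q+1}}\le\|\pl_tw\|_{L^{q+1}}$. For a.e.~$x$, we have $M^h(x,\cdot)\to M(x,\cdot)$ uniformly, with the majorant $|\psi|+\max_t|w|\in L^{q+1}(D)$. Therefore $\pl_tM^h\rightharpoonup\pl_tM$ in $L^{q+1}$, and the second integral in \eqref{disc} converges to the one in \eqref{run}. By \eqref{disc}, $M_n-\psi$ is bounded in $W^{1,p}_o(D)$, so it converges weakly to $M(\cdot,t_1)-\psi$. Lower semicontinuity of the convex integral now yields \eqref{run}.
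\end{proof}

Varying $\psi$ turns \eqref{run} into an elliptic inequality.

\begin{proposition}\label{P:env}
Let $w$ be bounded, $k\in\rr$ and $\Gamma\ge0$. Suppose that $w(\cdot,t_0)\le k$, and that $g\ge-\Gamma$ a.e.~in $\{\pl_tw>0\}$. Then
\[
U(x)=\max\Big\{k,\ \max_{t_0\le t\le t_1}w(x,t)\Big\}
\]
belongs to $W^{1,p}_{\rm loc}(D)$ and satisfies $\dvg\A(x,DU)\ge-\Gamma$ weakly in $D$.
\end{proposition}

\begin{proof}
Let $D'\Subset D$ be open. Take a Lipschitz function $\psi\ge k$ that equals $k$ in $D'$ and exceeds $\essup w$ near $\pl D$. Proposition~\ref{P:run} shows that $U\in W^{1,p}(D')$.

Now let $0\le\vp\in C_o^\infty(D')$ and $\eps>0$. We apply Proposition~\ref{P:run} in $D'$ with $\psi=\max\{U-\eps\vp,k\}$. This is allowed since $(w-\psi)_+\le U-\psi\le\eps\vp$. Here $M(\cdot,t_1)=U$ and $g\,\pl_tM\ge-\Gamma\pl_tM$. Since $F\ge0=F(x,0)$,
\[
\int_{D'}F(x,DU)\dx-\Gamma\eps\int_{D'}\vp\dx\le\int_{D'}F(x,D\psi)\dx\le\int_{D'}F(x,DU-\eps D\vp)\dx .
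\]
Dividing by $\eps$ and letting $\eps\to0$ gives $\int\A(x,DU)\cdot D\vp\dx\le\Gamma\int\vp\dx$.
\end{proof}

When $q\ge p-1$, the usual energy inequality of the gradient flow can be localized as well.

\begin{proposition}\label{P:two}
Let $q\ge p-1$, and let $u$ be a weak solution with $0\le u\le1$ in $\overline{K_2}\times[-2,0]$. Then $u(\cdot,0)\in W^{1,p}(K_1)$ and
\[
\int_{K_1}|Du(\cdot,0)|^p\dx+\iint_{K_1\times(-1,0)}|\pl_tu|^{q+1}\dx\dt\le\gm .
\]
\end{proposition}

\begin{proof}
Let $p'=\frac p{p-1}$, $n=qp'\ge p$ and $m=(q+1)p'$. Fix a smooth cutoff function $\zeta$ that equals $1$ in $K_1\times(-1,0]$ and vanishes near the parabolic boundary of $K_2\times(-2,0]$. For $\tau\in(-1,0)$ put
\[
X=\iint|\pl_tu|^{q+1}\zeta^m\dx\dt,\qquad Y=\iint|Du|^p\zeta^n\dx\dt ,
\]
where the integrals are over $K_2\times(-2,\tau)$. Test the equation with $\zeta^m(u(\cdot,t)-u(\cdot,t-h))/h$, and use
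\[
\A(x,Du(t))\cdot\big(Du(t)-Du(t-h)\big)\ge F(x,Du(t))-F(x,Du(t-h)).
\]
As $h\to0$, the difference quotients converge to $\pl_tu$ in $L^{q+1}$ and hence in $L^p$. For a.e.~$\tau$ we obtain
\[
C_oX+\int_{K_2\times\{\tau\}}F(x,Du)\zeta^m\dx\le\gm\iint\big(|Du|^p+|\pl_tu||Du|^{p-1}\big)\zeta^{m-1}\dx\dt .
\]
By Young's inequality and $|\pl_tu|^p\le1+|\pl_tu|^{q+1}$, the right-hand side is at most $\frac12C_oX+\gm Y+\gm$.

Testing with $u\zeta^n$ gives
\[
Y\le\gm+\gm\iint|\pl_tu|^q\zeta^n\dx\dt\le\gm+\gm X^{\frac q{q+1}}.
\]
Thus $X$ and $\int_{K_1}|Du(\cdot,\tau)|^p\dx$ are bounded by $\gm$. Let $\tau\to0$ and use lower semicontinuity.
\end{proof}

\section{Preliminary Tools}

The only regularity results we import are the local maximum estimate and the weak Harnack inequality for elliptic equations; see \cite{Serrin,Tr} and \cite[Chapter~3]{MZ}.

\begin{lemma}\label{L:ell}
There are $\gm,\eps_o>0$, depending only on the data, such that the following holds for every bounded, non-negative $U\in W^{1,p}_{\rm loc}(K_{4R})$ and every $\Gamma\ge0$. If $\dvg\A(x,DU)\ge-\Gamma$ in $K_{4R}$, then
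\begin{equation}\label{E1}
\essup_{K_{2R}}U\le\gm\Big(\fint_{K_{3R}}U^p\dx\Big)^{\frac1p}+\gm(\Gamma R^p)^{\frac1{p-1}} .
\end{equation}
If $\dvg\A(x,DU)\le\Gamma$ in $K_{4R}$, then
\begin{equation}\label{E2}
\Big(\fint_{K_{2R}}U^{\eps_o}\dx\Big)^{\frac1{\eps_o}}\le\gm\essinf_{K_{2R}}U+\gm(\Gamma R^p)^{\frac1{p-1}} .
\end{equation}
\end{lemma}

In the rest of this section, $v$ is a weak super-solution to \eqref{eq} -- \eqref{hom} that is bounded and non-negative in a compact cylinder $\mathcal Q\subset E_T$. The first lemma holds for all $p>1$ and $q>0$. Parts (i) and (ii) are of De Giorgi type, and part (iii) is the basic expansion of positivity.

\begin{lemma}\label{L:DG}
There are $B>1$ and $\nu,\delta,\eta_o\in(0,1)$, depending only on the data, such that the following holds for $k,\rho>0$ and $\theta=\theta(k,\rho)$.
\begin{enumerate}
\item[(i)] If $Q=K_\rho(y)\times[s-B\theta,s]\subset\mathcal Q$ and $|\{v<k\}\cap Q|\le\nu\rho^N\theta$, then $v\ge\frac12k$ in $K_{\rho/2}(y)\times[s-\frac14B\theta,s]$.
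\item[(ii)] If $K_\rho(y)\times[s,s']\subset\mathcal Q$, $s'-s\le\delta\theta$, and $v(\cdot,s)\ge k$ in $K_\rho(y)$, then $v\ge\frac12k$ in $K_{\rho/2}(y)\times[s,s']$.
\item[(iii)] If $K_{4\rho}(y)\times[s-B\theta,s]\subset\mathcal Q$ and $v\ge k$ in $K_\rho(y)\times[s-B\theta,s]$, then $v(\cdot,s)\ge\eta_ok$ in $K_{2\rho}(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, let $k=\rho=1$ and $(y,s)=(0,0)$. Then $u=1-v\le1$ is a sub-solution for the reflected potential. Put
\[
w=u+\kappa t,\qquad g=a[\pl_tu]^q,\qquad U=\max_{t\in\overline I}w_+(\cdot,t),
\]
where $\kappa=1/B$ and $I=(-B,0)$ in (i) and (iii), while $\kappa=0$ and $I=(0,s')$ in (ii). In all cases $w\le u\le1$, and $w\le0$ at the initial time. Moreover $g\ge-C_1\kappa^q$ where $\pl_tw>0$. Thus $0\le U\le1$, and Proposition~\ref{P:env} applies with $\Gamma=C_1B^{-q}$.

In case (iii) we have $U=0$ in $K_1$. Applying \eqref{E2} to $1-U$ in $K_4$ gives
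\[
2^{-N/\eps_o}\le\gm\essinf_{K_2}(1-U)+\gm B^{-\frac q{p-1}} .
\]
Since $v(\cdot,0)\ge1-U$, this proves (iii) for all large $B$.

In cases (i) and (ii), \eqref{E1} and $U^p\le U$ give
\begin{equation}\label{supU}
\essup_{K_{1/2}}U\le\gm\Big(\int_{K_{3/4}}U\dx\Big)^{\frac1p}+\gm B^{-\frac q{p-1}} .
\end{equation}
Fix $B$ so large that (iii) holds and the last term is at most $\frac18$.

To bound the integral, apply Proposition~\ref{P:run} in $K_1\times I$ with a fixed Lipschitz function $0\le\psi\le1$ that vanishes in $K_{3/4}$ and equals $1$ near $\pl K_1$. Where $\pl_tM>0$ we have $\pl_tu=\pl_tM-\kappa$. Considering $\pl_tM\ge2\kappa$ and $\pl_tM<2\kappa$ separately, we find
\[
g\,\pl_tM\ge2^{-q}C_o(\pl_tM)^{q+1}-\gm\kappa^{q+1}.
\]
As $\kappa^{q+1}|I|\le1$, inequality \eqref{run} gives $\|\pl_tM\|_{L^{q+1}(K_1\times I)}\le\gm$. Up to a null set,
\[
\{\pl_tM>0\}\subset\{w=M>0\}\subset\{v<1\}.
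\]
Hence, by H\"older's inequality,
\[
\int_{K_{3/4}}U\dx\le\iint_{K_1\times I}\pl_tM\dx\dt\le\gm\big|\{v<1\}\cap(K_1\times I)\big|^{\frac q{q+1}} .
\]
If the last measure is at most $\nu$ and $\nu$ is small, then \eqref{supU} yields $U\le\frac14$ in $K_{1/2}$. Since $u\le U-\kappa t$, this proves (i). It also proves (ii), with $\delta=2^{-N}\nu$.
\end{proof}

When $q\ge p-1$, positivity can be spread over any distance in an arbitrarily short time.

\begin{lemma}\label{L:fast}
Let $q\ge p-1$, $0<r\le\frac12$, $L\ge1$ and $k,\tau>0$. There is $\eta>0$, depending only on these numbers and the data, with the following property. If $K_{2L}(y)\times[s,s']\subset\mathcal Q$ and $v\ge k$ in $K_r(y)\times[s,s']$, then $v\ge\eta$ in $K_L(y)\times[s+\tau,s']$.
\end{lemma}

\begin{proof}
Let $\rho=L/n$, where $n\in\mathbb N$ is so large that
\[
\rho\le\min\{k,r,\tfrac14\}\qquad\text{and}\qquad nB\theta(\rho,\rho)=LB\rho^{1/q}\le\tau .
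\]
We claim that, for $i=0,\dots,n$,
\[
v\ge\eta_o^i\rho\quad\text{in }K_{r+i\rho}(y)\times[s+iB\theta(\rho,\rho),s'].
\]
This is clear for $i=0$. To pass from $i$ to $i+1$, apply Lemma~\ref{L:DG}(iii) at the level $\eta_o^i\rho$ to the cubes $K_\rho(z)\subset K_{r+i\rho}(y)$. This is possible since $K_{4\rho}(z)\subset K_{2L}(y)$, and since $q\ge p-1$ implies $\theta(\eta_o^i\rho,\rho)\le\theta(\rho,\rho)$. The lemma follows with $\eta=\eta_o^n\rho$.
\end{proof}

When $q\le p-1$, positivity on a single time slice spreads after a waiting time. This is the only place where \eqref{hom} is used.

\begin{lemma}\label{L:slow}
Let $q\le p-1$ and $L\ge1$. There is $\Lambda_o(L)>0$, and for each $\Lambda\ge\Lambda_o(L)$ there is $\eta(L,\Lambda)\in(0,1)$, both depending also on the data, with the following property. Suppose that $K_{2L\rho}(y)\times[s,s']\subset\mathcal Q$,
\[
v(\cdot,s)\ge k\ \text{ in }K_\rho(y),\qquad\text{and}\qquad\Lambda_o(L)\le\frac{s'-s}{\theta(k,\rho)}\le\Lambda .
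\]
Then $v(\cdot,s')\ge\eta(L,\Lambda)k$ in $K_{L\rho}(y)$.
\end{lemma}

\begin{proof}
Let $k=\rho=1$ and $(y,s)=(0,0)$.

Suppose first that $q=p-1$. If $\frac12\delta\le s'\le\delta$, then Lemma~\ref{L:DG}(ii) and Lemma~\ref{L:fast} give $v(\cdot,s')\ge\eta_1(L)>0$ in $K_L\supset K_1$. Now $\theta$ does not depend on the level, so this step can be repeated. Any $s'\ge\frac12\delta$ is reached in $\lceil s'/\delta\rceil$ steps of equal admissible length. The claim follows with $\Lambda_o=\frac12\delta$.

Suppose now that $q<p-1$, and put $\alpha=\frac q{p-1-q}$ and $c=\frac12\delta^\alpha$. For $1\le t\le s'$, the level $k_t=(\delta/t)^\alpha\le1$ satisfies $\delta\theta(k_t,1)=t$. So Lemma~\ref{L:DG}(ii) gives
\begin{equation}\label{decay}
t^\alpha v\ge c\quad\text{in }K_{1/2}\times[1,s'].
\end{equation}
With $\kappa>0$ to be chosen, let $s'\ge\Lambda_o:=e^{c/\kappa}$. In $K_{2L}\times(1,s')$ define
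\[
w=\kappa\ln(t/s')-t^\alpha v,\qquad g=-t^{\alpha(p-1)}a[\pl_tv]^q .
\]
By \eqref{hom}, this pair satisfies \eqref{wg} for the reflected potential. Also $w(\cdot,1)\le-c$. Where $\pl_tw>0$ we have $\pl_tv\le\kappa t^{-\alpha-1}$, because $v\ge0$. At such points
\[
g\ge-C_1\kappa^qt^{\alpha(p-1)-(\alpha+1)q}=-C_1\kappa^q .
\]
By Proposition~\ref{P:env}, the non-negative function
\[
V=\min\Big\{c,\ \min_{1\le t\le s'}\big(t^\alpha v(\cdot,t)+\kappa\ln(s'/t)\big)\Big\}
\]
satisfies $\dvg\A(x,DV)\le C_1\kappa^q$ in $K_{2L}$. By \eqref{decay}, $V=c$ in $K_{1/2}$. Hence \eqref{E2} yields
\[
c\,(2L)^{-N/\eps_o}\le\gm\essinf_{K_L}V+\gm(\kappa^qL^p)^{\frac1{p-1}} .
\]
Choose $\kappa$ so that the last term is half of the left-hand side. Since $v(\cdot,s')\ge\Lambda^{-\alpha}V$, the claim follows.
\end{proof}

The last lemma takes the place of Proposition~\ref{P:two} when $q<p-1$.

\begin{lemma}\label{L:ink}
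Let $q\le p-1$. There are $k_*,r_*\in(0,1)$, depending only on the data, with the following property. If $K_2\times[-1,2]\subset\mathcal Q$ and
\[
\big|\{v\ge\tfrac12\}\cap(K_1\times(0,1))\big|\ge\tfrac12|K_1|,
\]
then $v(\cdot,s)\ge k_*$ in $K_{r_*}(y)$ for some $(y,s)\in K_2\times(-1,2)$.
\end{lemma}

\begin{proof}
\emph{Step 1. Cells.} For a level $k>0$, the \emph{$k$-cells of generation $n$} are the sets $K_\rho(y)\times(s-h,s]$ with
\[
\rho=2^{-n},\qquad h=B\theta(k,1)2^{-\lfloor np/q\rfloor},\qquad y\in\rho(2\mathbb Z+1)^N,\qquad s\in h\mathbb Z .
\]
Up to null sets they form nested partitions of $\rr^{N+1}$, and $B\theta(k,\rho)\le h\le2B\theta(k,\rho)$. The \emph{parent} of a cell is the cell of the previous generation that contains it.

Let $G$ be a measurable set on which $v\ge k$ a.e., and put $\nu_1=\nu/(2^{N+1}B)$. Call a $k$-cell $C$ \emph{full} if $|C\setminus G|\le\nu_1|C|$. For a full cell, Lemma~\ref{L:DG}(i) gives
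\begin{equation}\label{full}
v(\cdot,s)\ge\tfrac12k\quad\text{in }K_{\rho/2}(y).
\end{equation}
Let $K'\times(s'-h',s']$ be its parent. Then $K'\subset K_{3\rho}(y)$ and $0\le s'-s\le h'$. The ratio $h'/\theta(\frac k2,\frac\rho2)$ lies between $B\theta(2,4)$ and $2B\theta(2,4)$. By Lemma~\ref{L:slow} with $L=6$, there is $\ell>0$, and for each $m>\ell$ there is $\eta_m\in(0,1)$, such that
\begin{equation}\label{stack}
v\ge\eta_mk\quad\text{in the \emph{stack} }K'\times(s'+\ell h',s'+mh').
\end{equation}
Here $\ell$ depends only on the data, and $\eta_m$ on the data and $m$. These conclusions require $K_{6\rho}(y)\times[s'-h',s'+mh']\subset\mathcal Q$, which will be ensured below.

\emph{Step 2. Constants.} Fix $m$ and then $J\in\mathbb N$ such that
\[
\lambda:=\frac{m-\ell}{(m+1)(1-\nu_1)}>1,\qquad\tfrac12\lambda^J|K_1|>3|K_2| .
\]
Put $k_j=\frac12\eta_m^j$. Fix $n_o$ so large that, for every $j\le J$, the $k_j$-cells of generation $n_o$ satisfy $2\rho+(m+1)h\le1/(8J)$. From now on we consider only generations $n\ge n_o$.

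\emph{Step 3. Growth of measure.} Let $G_0=\{v\ge k_0\}\cap(K_1\times(0,1))$. Suppose that for some $j<J$ we have a set $G_j$ on which $v\ge k_j$ a.e., which satisfies $|G_j|\ge\lambda^j|G_0|$, and which lies within distance $j/(8J)$ of $K_1\times(0,1)$ in the maximum norm. Every full $k_j$-cell for $G_j$ meets $G_j$, so the cylinders needed in Step~1 lie in $K_2\times(-1,2)$.

If some cell of generation $n_o$ is full, then \eqref{full} proves the lemma with $k_*=\frac12k_J$ and $r_*=2^{-n_o-1}$.

Otherwise, by the differentiation theorem for nested partitions, almost every point of $G_j$ lies in a maximal full cell of generation larger than $n_o$. Let $P$ be the union of the parents of these cells, and let $G_{j+1}$ be the union of the corresponding stacks. None of these parents is full, and $P$ is the disjoint union of the maximal ones. Hence
\[
|G_j|\le(1-\nu_1)|P| .
\]
Fix $x$, and let $(b,d)$ be a component of the open set $\{t:(x,t)\in G_{j+1}\}$. If a stack contributes an interval to this component, then $(m-\ell)h'\le d-b$, and so
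\[
(s'-h',s']\subset\Big[b-\frac{\ell+1}{m-\ell}(d-b),\,d\Big].
\]
Summing over the components and integrating in $x$ gives $|P|\le\frac{m+1}{m-\ell}|G_{j+1}|$. Thus $|G_{j+1}|\ge\lambda|G_j|$. By \eqref{stack}, $v\ge k_{j+1}$ a.e.~in $G_{j+1}$, and this set lies within distance $1/(8J)$ of $G_j$.

The construction cannot reach $G_J$, since that set would lie in $K_2\times(-1,2)$ and have measure larger than $3|K_2|$. So a full cell of generation $n_o$ occurs at some step.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{The proof begins}
We shall find $S\ge2$, $\tau\in(0,1]$ and $\eta\in(0,\frac12]$, depending only on the data, such that every weak solution in $\overline{K_8}\times[-S,0]$ satisfies
\begin{equation}\label{red}
\essosc_{K_8\times(-S,0]}u\le1\quad\Longrightarrow\quad\essosc_{K_1\times(-\tau,0]}u\le1-\eta .
\end{equation}
After adding a constant we may assume $0\le u\le1$. Then $u$ and $1-u$ are both non-negative solutions. It suffices to bound one of them from below by a positive constant in $K_1\times(-\tau,0]$.

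\subsection{Reduction of oscillation for $q\ge p-1$}\label{S:fast}
Take $S=2$. Let $r=1/n$, where the integer $n$ is so large that $\sigma:=B\theta(\frac14,r)\le1$. Cut the layer $K_1\times(-\sigma,0]$ into $n^N$ cylinders
\[
C_i=K_r(y_i)\times(-\sigma,0],
\]
and let $c_i$ be the mean of $u(\cdot,0)$ over $K_r(y_i)$. By Poincar\'e's inequality and Proposition~\ref{P:two},
\begin{align*}
\sum_i\iint_{C_i}|u-c_i|\dx\dt&\le\gm\sigma r\int_{K_1}|Du(\cdot,0)|\dx+\sigma\iint_{K_1\times(-\sigma,0)}|\pl_tu|\dx\dt\\
&\le\gm\sigma\big(r+\sigma^{\frac q{q+1}}\big).
\end{align*}
Choose $i$ for which the summand is smallest. Let $v=u$ if $c_i\ge\frac12$, and $v=1-u$ otherwise. Then $|u-c_i|\ge\frac14$ wherever $v<\frac14$, so
\[
\big|\{v<\tfrac14\}\cap C_i\big|\le\gm\big(r+\sigma^{\frac q{q+1}}\big)\,r^N\theta(\tfrac14,r).
\]
Fix $n$, in terms of the data, so that $\gm(r+\sigma^{q/(q+1)})\le\nu$. Lemma~\ref{L:DG}(i) gives
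\[
v\ge\tfrac18\quad\text{in }K_{r/2}(y_i)\times[-\tfrac14\sigma,0].
\]
By Lemma~\ref{L:fast} with $L=2$, we get $v\ge\eta$ in $K_2(y_i)\times[-\frac18\sigma,0]$. Since $K_1\subset K_2(y_i)$, this proves \eqref{red} with $\tau=\frac18\sigma$.

\subsection{Reduction of oscillation for $q<p-1$}
Take $k_*$ and $r_*$ from Lemma~\ref{L:ink}, and put
\[
L=3/r_*,\qquad\theta_*=\theta(k_*,r_*),\qquad S=4+\Lambda_o(L)\theta_* .
\]
Shift time so that the cylinder becomes $K_8\times(-1,S-1]$. One of $v=u$ and $v=1-u$ satisfies the hypothesis of Lemma~\ref{L:ink}. Hence $v(\cdot,s)\ge k_*$ in $K_{r_*}(y)$ for some $(y,s)\in K_2\times(-1,2)$.

For $t\in[S-2,S-1]$ we have $\Lambda_o(L)\le(t-s)/\theta_*\le S/\theta_*$. Also $K_6(y)\subset K_8$. Lemma~\ref{L:slow} therefore gives
\[
v\ge\eta(L,S/\theta_*)\,k_*\quad\text{in }K_3(y)\times[S-2,S-1].
\]
Since $K_1\subset K_3(y)$, this proves \eqref{red} with $\tau=1$.

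\subsection{The final argument}
By scaling, let $\omega=\rho=1$ and $(x_o,t_o)=(0,0)$. Choose $\lambda\in(0,\frac18]$ with $S\theta(1,\lambda)\le\tau$ and $S\theta(1-\eta,\lambda)\le\tau$. For $j\ge0$ set
\[
\omega_j=(1-\eta)^j,\quad\rho_j=\lambda^{j+1},\quad\theta_j=\theta(\omega_j,\rho_j),\quad Q^{(j)}=K_{8\rho_j}\times(-S\theta_j,0].
\]
Then $Q^{(0)}\subset Q_1$ and $Q^{(j+1)}\subset K_{\rho_j}\times(-\tau\theta_j,0]$. Induction and the rescaled form of \eqref{red} show that $\essosc_{Q^{(j)}}u\le\omega_j$ for all $j$.

Let $\lambda_1=\min\{\lambda,\theta(1-\eta,\lambda)^{q/p}\}$. Then $Q_r\subset Q^{(j)}$ whenever $r\le\lambda_1^{j+1}$. This gives the oscillation estimate of the theorem with
\[
\beta=\frac{\ln(1-\eta)}{\ln\lambda_1}\in(0,1).
\]
On a compact subset of $E_T$, the estimate applies at every point with the same $\omega$ and $\rho$. Hence $u$ has a locally H\"older continuous representative.\qed

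\section{Proof of Theorem \ref{T2}}

By scaling, let $(x_o,t_o)=(0,0)$ and $u(0,0)=\rho=1$. With the constants of Lemma~\ref{L:slow}, put $b=\Lambda_o(2)$ and define $\mu>0$ by $2^{-\mu}=\eta(2,b)$. Then
\begin{equation}\label{dbl}
u(\cdot,s)\ge k\ \text{ in }K_r(y)\quad\Longrightarrow\quad u\big(\cdot,s+b\theta(k,r)\big)\ge2^{-\mu}k\ \text{ in }K_{2r}(y),
\end{equation}
as long as the corresponding closed cylinder over $K_{4r}(y)$ lies in $E_T$.

\subsection{Locating a cube of positivity}
For $\sigma\in[0,1]$ let $P_\sigma=[-\sigma,\sigma]^N\times[-\sigma,0]$. The continuous function $(1-\sigma)^\mu\max_{P_\sigma}u$ equals $1$ at $\sigma=0$ and vanishes at $\sigma=1$. Let it attain its maximum at $\sigma_*<1$. Put $d=\frac12(1-\sigma_*)$, and choose $(x_1,t_1)\in P_{\sigma_*}$ with $k_1:=u(x_1,t_1)=\max_{P_{\sigma_*}}u$. Then
\[
k_1\ge(2d)^{-\mu}\ge1,\qquad0\le u\le2^\mu k_1\ \text{ in }K_d(x_1)\times(t_1-d,t_1].
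\]
Since $q\le p-1$, we have $\theta(2^\mu k_1,d)\le d^{p/q}\le d$. So Theorem~\ref{T1} applies with $\omega=2^\mu k_1$. It gives $\eps\in(0,1)$, depending only on the data, such that $u(\cdot,t_1)\ge\frac12k_1$ in $K_{\eps d}(x_1)$. Choosing $n\in\mathbb N$ with $\frac12\eps d<2^{-n}\le\eps d$, we get
\[
u(\cdot,t_1)\ge c_o2^{n\mu}\quad\text{in }K_{2^{-n}}(x_1),\qquad c_o=\tfrac12(\eps/4)^\mu .
\]

\subsection{Expanding the cube}
After $n+1$ applications of \eqref{dbl} we have $u(\cdot,t_2)\ge k_2:=2^{-\mu}c_o$ in $K_2(x_1)\supset K_1$, where
\[
t_2=t_1+b\sum_{i=0}^n\theta\big(c_o2^{i\mu},2^{-i}\big).
\]
As $\theta(2^\mu,\frac12)\le2^{-p/q}$, there is $c_1>0$, depending only on the data, with $-1\le t_2\le c_1$.

Put $c=c_1+\Lambda_o(1)\theta(k_2,1)$. Apply Lemma~\ref{L:slow} between the times $t_2$ and $c$, with $L=1$ and $\Lambda=(c+1)/\theta(k_2,1)$. It gives $u(\cdot,c)\ge\eta(1,\Lambda)k_2$ in $K_1$. All cylinders used lie in $\overline{K_5}\times[-1,c]$, so the theorem is proved.\qed

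\section{Proof of Theorem \ref{T3}}\label{S:uniq}

\subsection{The initial datum is attained uniformly}
We show that for each $\eps>0$ there is $\kappa>0$ with
\begin{equation}\label{init}
|u(\cdot,t)-u_o|\le6\eps+\kappa t\quad\text{in }E,\qquad0\le t\le T .
\end{equation}
The same then holds for $v$, and in particular both solutions are bounded.

Extend $F$ by $\frac{C_o}p|\xi|^p$ for $x\notin E$. Take an open cube $K\supset\overline E$ and $f\in C_o^\infty(K)$ with $|f-u_o|\le\eps$ in $E$. Let $f_n$ minimize
\[
z\mapsto\int_K\Big(F(x,Dz)+\frac n2(z-f)^2\Big)\dx\quad\text{in }W^{1,p}_o(K)\cap L^2(K).
\]
Truncation shows that $|f_n|\le\|f\|_\infty$, and comparison with $z=f$ shows that $f_n\to f$ in $L^2$. Moreover $\dvg\A(x,Df_n)=n(f_n-f)$.

On any cube $K_{4R}(y)\subset K$, the function $(f_n-\sup_{K_{4R}(y)}f)_+$ is therefore an elliptic sub-solution that tends to zero in $L^p$. By \eqref{E1}, it tends to zero uniformly in $K_{2R}(y)$. The same argument applies from below. Covering $\overline E$ by finitely many small cubes, we find $n$ with $|f_n-u_o|\le3\eps$ in $E$.

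Put $\psi=f_n+3\eps\ge u_o$. Then $|\dvg\A(x,D\psi)|\le\Gamma$ for some constant $\Gamma$. Define $\kappa$ by $C_o\kappa^q=\Gamma+1$, and apply Proposition~\ref{P:run} in $E\times(0,T)$ to $w=u-\kappa t$ and $g=a[\pl_tu]^q$. Where $\pl_tM>0$ we have $g\ge\Gamma+1$. With $Z=M(\cdot,T)-\psi\in W^{1,p}_o(E)$, inequality \eqref{run} and convexity give
\[
(\Gamma+1)\int_EZ\dx\le-\int_E\A(x,D\psi)\cdot DZ\dx\le\Gamma\int_EZ\dx .
\]
Since $Z\ge0$, it follows that $Z=0$, that is, $u\le\psi+\kappa t$. The same argument for $-u$ completes the proof of \eqref{init}.

\subsection{Doubling the time variable}
Let $u_o\le v_o$ and $|u|,|v|\le H$. Suppose that $u\le v$ fails. Then there is $\sigma>0$ with
\[
m_o:=\essup_{E_T}(u-v-\sigma t)>0 .
\]
By \eqref{init}, there is $t_*\in(0,\frac12T)$ such that $u(\cdot,s)-v(\cdot,s')\le\frac12m_o$ for all $s,s'\in[0,2t_*]$. Fix $\eps>0$ so small that
\[
\frac{t_*^2}{2\eps}\ge2H+1,\qquad h:=\frac{\sigma\eps}3\le t_*,\qquad d:=\frac{\sigma h}9<\min\{1,\tfrac12m_o\}.
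\]
Define
\[
U(x,t)=\max_{0\le s\le T}\Big(u(x,s)-\frac{(s-t)^2}{2\eps}\Big),\qquad V(x,t)=\min_{0\le s\le T}\Big(v(x,s)+\frac{(s-t)^2}{2\eps}\Big),
\]
and let $m=\essup_{E_T}(U-V-\sigma t)\ge m_o$. The functions $U$ and $V$ are continuous in $t$, so $U-V-\sigma t\le m$ for a.e.~$x$ and all $t$. The extrema are attained where $|s-t|\le t_*$. Hence $U-V\le\frac12m_o$ for $t\le t_*$.

We can therefore fix $t>t_*$ such that $u(\cdot,t)-u_o$ and $v(\cdot,t)-v_o$ lie in $W_o^{1,p}(E)$, and such that
\[
\vp=\big(U(\cdot,t)-V(\cdot,t)-\sigma t-m+d\big)_+
\]
is positive on a set of positive measure. Note that $0\le\vp\le d$. From now on $U$ and $V$ denote the slices at this time.

Let $w(x,s)=u(x,s)-(s-t)^2/(2\eps)$. Then $w(\cdot,0)\le u(\cdot,t)-1$. Proposition~\ref{P:run} with $\psi=u(\cdot,t)$ shows that $U-u_o\in W^{1,p}_o(E)$. Likewise $V-v_o\in W^{1,p}_o(E)$. Since $\vp\le((U-u_o)-(V-v_o))_+$, we get $\vp\in W^{1,p}_o(E)$.

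Apply Proposition~\ref{P:run} to $w$ once more, now with $\psi=U-\vp$. Apply it also to $\widetilde w=-v-(s-t)^2/(2\eps)$, with $\psi=-V-\vp$ and the reflected potential. Denoting the running maxima by $M$ and $\widetilde M$, we obtain
\begin{align*}
\int_EF(x,DU)\dx+\iint_{E_T}a[\pl_su]^q\pl_sM\dx\ds&\le\int_EF(x,DU-D\vp)\dx,\\
\int_EF(x,DV)\dx-\iint_{E_T}a[\pl_sv]^q\pl_s\widetilde M\dx\ds&\le\int_EF(x,DV+D\vp)\dx .
\end{align*}
Almost everywhere, either $D\vp=0$ or $D\vp=DU-DV$. So the terms containing $F$ cancel when the two inequalities are added, and
\begin{equation}\label{contra}
\int_Ea(x)\int_0^T\big([\pl_su]^q\pl_sM-[\pl_sv]^q\pl_s\widetilde M\big)\ds\dx\le0 .
\end{equation}
For a.e.~$x$, both $\pl_sM(x,\cdot)$ and $\pl_s\widetilde M(x,\cdot)$ are non-negative with integral $\vp(x)$. In particular, the inner integral vanishes where $\vp=0$.

\subsection{The final argument}
Let $\vp(x)>0$, and let $s,s'$ be times with $\pl_sM(x,s)>0$ and $\pl_s\widetilde M(x,s')>0$. Outside null sets, Proposition~\ref{P:run} gives
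\[
w(x,s)\ge U(x)-d,\qquad\widetilde w(x,s')\ge-V(x)-d,
\]
and
\[
\pl_su(x,s)>\frac{s-t}\eps,\qquad\pl_sv(x,s')<\frac{t-s'}\eps .
\]
The quadratic polynomial
\[
\Phi(\tau)=u(x,s)-v(x,s')-\frac{(s-\tau)^2+(s'-\tau)^2}{2\eps}-\sigma\tau
\]
satisfies $\Phi\le m$ on $[0,T]$ and $\Phi(t)\ge m-3d$. From $\Phi(t-h)=\Phi(t)-h\Phi'(t)-h^2/\eps$ we infer
\[
\frac{s-t}\eps-\frac{t-s'}\eps-\sigma=\Phi'(t)\ge-\frac{3d}h-\frac h\eps=-\frac{2\sigma}3 .
\]
Hence $\pl_su(x,s)>\pl_sv(x,s')$. The inner integral in \eqref{contra} equals
\[
\frac1{\vp(x)}\int_0^T\!\!\int_0^T\big([\pl_su(x,s)]^q-[\pl_sv(x,s')]^q\big)\,\pl_sM(x,s)\,\pl_s\widetilde M(x,s')\ds\ds',
\]
so it is positive for a.e.~$x$ with $\vp(x)>0$. This contradicts \eqref{contra}. Therefore $u\le v$.\qed

\end{document}
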